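\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\DeclareMathOperator{\ad}{ad}

\title[Subgroups of parafree groups]{Subgroups of parafree groups up to finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to finite index, the finitely generated subgroups of parafree groups. Ionin, Ivanov, Kuzminskiy and Mikhailov showed recently that these subgroups are hyperbolic, locally quasiconvex and virtually free-by-cyclic. We prove the converse: every group with these three properties has a subgroup of finite index which embeds in the pronilpotent completion of the free group of rank two, and hence in a free pro-$p$ group for every prime $p$. This applies to one-relator groups with torsion and to convex cocompact Kleinian groups of infinite covolume.
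\end{abstract}

\maketitle

\section{Introduction}

Following Baumslag \cite{Ba67}, we call a group \textit{parafree} when it is residually nilpotent and has the same lower central quotients as some free group. We do not require finite generation. A basic example is the pronilpotent completion $\hF$ of the free group $F$ of rank two. It embeds in the free pro-$p$ group of rank two for every prime $p$.

Which finitely generated groups lie inside a parafree group? This problem, together with its analogue for free pro-$p$ groups, has been approached from two sides. On the side of constructions, Jaikin-Zapirain \cite{Ja24} showed that certain iterated extensions of centralizers embed in free pro-$p$ groups. With this method, Jaikin-Zapirain and Morales \cite{JM21} characterized the parafree fundamental groups of graphs of groups with cyclic edge groups. Both constructions rely on splittings over abelian subgroups.

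On the side of restrictions, Baumslag's Parafree Conjecture was proved recently by Tursunbaev and Ignatev \cite{TI26} and by Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM26}. The second paper shows that every finitely generated subgroup of a parafree group is hyperbolic, locally quasiconvex and virtually free-by-cyclic. Here and below, the free kernel of a free-by-cyclic group may have infinite rank.

Our main result says that, up to finite index, there are no other restrictions.

\begin{teo}\label{main}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item Some subgroup of finite index in $G$ embeds in a parafree group.
\item Some subgroup of finite index in $G$ embeds in $\hF$.
\item The group $G$ is hyperbolic, locally quasiconvex and virtually free-by-cyclic.
\end{enumerate}
\end{teo}

The new implication is (3)$\Rightarrow$(2). It requires no splitting of $G$ over an abelian subgroup.

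\begin{cor}\label{universal}
There is a countable parafree group $Q$ with abelianization $\Z^2$ which contains a subgroup of finite index of every hyperbolic, locally quasiconvex, virtually free-by-cyclic group. For every prime $p$, the group $Q$ embeds in the free pro-$p$ group of rank two.
\end{cor}

\begin{cor}\label{examples}
Let $G$ be a finitely generated one-relator group with torsion or with negative immersions, or a convex cocompact Kleinian group of infinite covolume. Then $G$ has a subgroup of finite index which embeds in a parafree group and in a free pro-$p$ group for every prime $p$.
\end{cor}

The proof goes through a condition on cup products. We call a finite connected complex $X$ of dimension at most two \textit{flexible} if there are $\varphi,\chi\in H^1(X;\Z)$ such that $\varphi\cup\chi=0$ and the map
\begin{equation}\label{theta}
\Theta:H^1(X;\Z)\longrightarrow H^2(X;\Z)\oplus H^2(X;\Z),\qquad \beta\longmapsto(\varphi\cup\beta,\ \chi\cup\beta),
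\end{equation}
is surjective. For instance, closed orientable surfaces of genus at least two are flexible, and the torus is not.

\begin{teo}\label{criterion}
Let $X$ be a flexible complex. If $\pi_1(X)$ is residually torsion-free nilpotent, then it embeds in $\hF$.
\end{teo}

When $H^2(X;\Z)=0$, Stallings' theorem \cite{St65} shows that such a fundamental group is itself parafree. Second cohomology cannot in general be removed by passing to a finite cover, but flexibility can be achieved in this way.

\begin{teo}\label{covers}
Let $G$ be a locally quasiconvex hyperbolic group which has an epimorphism onto $\Z$ with free kernel. Then some subgroup of finite index in $G$ is the fundamental group of a flexible complex.
\end{teo}

The homomorphisms in Theorem \ref{criterion} are built by successive approximation along the lower central series, as in the classification of Demushkin groups \cite{La67}. The main point is to prove that a generic one is injective. Genericity arguments of this kind were used for surface groups in \cite{BGSS06}. In our setting the question reduces to the equation $[x,u]+[y,v]=0$ in a free Lie algebra. Theorem \ref{covers} rests on Wise's malnormal special quotient theorem.

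Section \ref{prelim} collects the known results that we need. In Section \ref{lie} we study the equation above, and in Section \ref{flexible} we construct flexible complexes and prove Theorem \ref{covers}. Section \ref{proofs} contains the proofs of Theorems \ref{criterion} and \ref{main} and of the two corollaries.

\section{Preliminaries}\label{prelim}

\subsection{General notation}
Throughout, $F$ is the free group on $x,y$, and $F_k=\gamma_k(F)$. The group $\hF=\varprojlim F/F_k$ carries the inverse limit topology, which is completely metrizable. We write $\hF_k$ for the kernel of $\hF\to F/F_k$.

We put $L_k=F_k/F_{k+1}$. Then $L=\bigoplus_k L_k$ is the free Lie ring on $x,y$, and
\begin{equation}\label{generation}
L_{k+1}=[x,L_k]+[y,L_k].
\end{equation}
The enveloping algebra of $L\otimes\Q$ is $\Lambda=\Q\langle x,y\rangle$. We denote its adjoint action on $L\otimes\Q$ by a dot, so that $x\cdot a=[x,a]$.

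Cohomology has integer coefficients unless others are displayed, and $H^*_c$ is cohomology with compact supports.

\subsection{Parafree groups}

\begin{pro}\cite[Theorem B and Section 2]{IIKM26}\label{necessary}
A finitely generated subgroup of a parafree group is hyperbolic, locally quasiconvex and virtually free-by-cyclic. It embeds in a free pro-$p$ group for every prime $p$.
\end{pro}

The next lemma is well known (compare \cite{Bo77}).

\begin{lem}\label{hull}
The group $\hF$ embeds in the pro-$p$ completion of $F$ for every prime $p$. Every countable subset of $\hF$ lies in a countable parafree subgroup with abelianization $\Z^2$.
\end{lem}

\begin{proof}
The first assertion holds because each $F/F_k$ is residually-$p$.

By \eqref{generation} and successive approximation, every $g\in\hF$ can be written as $x^ay^b[x,g_1][y,g_2]$ with $a,b\in\Z$ and $g_1,g_2\in\hF$. Fix one such expression for each $g$. A countable subset of $\hF$ lies in a countable subgroup $Q\geq F$ which is closed under $g\mapsto g_1$ and $g\mapsto g_2$. Then $Q=F[Q,Q]$, so $F/F_k\to Q/\gamma_k(Q)$ is onto. This map has a left inverse, because $\gamma_k(Q)\leq\hF_k$. The same inclusion shows that $Q$ is residually nilpotent.
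\end{proof}

\subsection{Lie algebras}\label{liefacts}
We use two classical facts on free Lie algebras over $\Q$ (see \cite{Re93}).

\begin{enumerate}
\item[(a)] \textit{Lazard elimination.} Let $V$ be a vector space. In the free Lie algebra on $\Q x\oplus\Q y\oplus V$, the ideal generated by $V$ is the free Lie algebra on the free $\Lambda$-module $\Lambda\otimes V$. Similarly, the elements $a_i=(\ad x)^i(y)$, $i\geq0$, freely generate an associative subalgebra $T$ of $\Lambda$, and $\Lambda=\bigoplus_{j\geq0}Tx^j$.
\item[(b)] \textit{The Shirshov--Witt theorem.} A graded subalgebra $\mathfrak h$ of $L\otimes\Q$ is free on any set of homogeneous elements which projects to a basis of $\mathfrak h/[\mathfrak h,\mathfrak h]$.
\end{enumerate}

Let $X$ be a finite connected complex and $\Gamma=\pi_1(X)$. The Malcev Lie algebra $\mathfrak g$ of $\Gamma$ is the inverse limit of the rational Lie algebras of the groups $\Gamma/\gamma_k(\Gamma)$; see \cite[Appendix A]{Qu69}. If $\Gamma$ is residually torsion-free nilpotent, then $\log g\neq0$ in $\mathfrak g$ for all $g\neq1$. A homomorphism $\Gamma\to\hF$ induces a continuous homomorphism from $\mathfrak g$ to $\prod_k L_k\otimes\Q$.

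Let $g_1,\dots,g_n\in\Gamma$ give a basis of $H_1(X;\Q)$, and let $e_1,\dots,e_n$ be the dual basis. Every element of $\mathfrak g$ is a Lie series in $\log g_1,\dots,\log g_n$. Moreover, the kernel of the commutator map $\bigwedge^2H_1(X;\Q)\to(\gamma_2(\Gamma)/\gamma_3(\Gamma))\otimes\Q$ is the image of the dual of the cup product \cite{Su75}. Hence:

\begin{enumerate}
\item[(c)] For each $w\in H_2(X;\Q)$ there is a Lie series
\[
R_w(t_1,\dots,t_n)=\sum_{i<j}\langle e_i\cup e_j,w\rangle[t_i,t_j]+(\text{terms of degree at least }3)
\]
such that $R_w(\log g_1,\dots,\log g_n)=0$ in $\mathfrak g$.
\end{enumerate}

\subsection{Special groups and Dehn fillings}

\begin{pro}\label{special}
A hyperbolic free-by-cyclic group is virtually compact special. In particular, it is virtually residually torsion-free nilpotent.
\end{pro}

The first assertion is due to Linton \cite{Li25b}, building on \cite{HW15,Ag13}. The second follows from \cite{HW08,DK92}.

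Virtually compact special groups are finitely presented, residually finite and good in the sense of Serre \cite{Sc14,MZ16}. We use goodness in the following form.

\begin{pro}\label{good}
If $H$ is virtually compact special and $q$ is a prime, then there is a subgroup $H_0$ of finite index in $H$ such that the restriction $H^2(H;\F_q)\to H^2(H_0;\F_q)$ is zero.
\end{pro}

A family $\{P_1,P_2\}$ of subgroups of $G$ is \textit{malnormal} if $P_i\cap gP_jg^{-1}\neq1$ implies $i=j$ and $g\in P_i$.

\begin{pro}\label{filling}
Let $G$ be a hyperbolic virtually compact special group, and let $\{P_1,P_2\}$ be a malnormal family of quasiconvex subgroups. Then there are normal subgroups $P_i'\unlhd P_i$ of finite index such that the normal closure $K$ of $P_1'\cup P_2'$ in $G$ has the following properties.
\begin{enumerate}
\item $K\cap P_i=P_i'$ for $i=1,2$.
\item The group $G/K$ is virtually compact special.
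\item There are left transversals $T_i$ of $P_iK$ in $G$ such that $K$ is the free product of the groups $gP_i'g^{-1}$, for $i=1,2$ and $g\in T_i$.
\end{enumerate}
\end{pro}

\begin{proof}
By the malnormal special quotient theorem \cite{Wi21,AGM16}, (2) holds as soon as each $P_i'$ lies in a certain subgroup of finite index in $P_i$. The group $G$ is hyperbolic relative to $\{P_1,P_2\}$ \cite{Bo12}. So (1) and (3) hold as soon as the $P_i'$ avoid a certain finite subset of $G\setminus\{1\}$, by \cite{Os07} and \cite{Su20} respectively. Both requirements can be met, since $G$ is residually finite.
\end{proof}

\section{Solutions of the equation $[x,u]+[y,v]=0$}\label{lie}

In this section we show that the equation of the title has enough solutions in $L\otimes\Q$ to detect every Lie polynomial which is not a consequence of it. For $n\geq1$ put
\[
\su=-\sum_{i=0}^{n-1}(-1)^i[a_i,a_{2n-1-i}],\qquad \sv=a_{2n}.
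\]
Both elements lie in $L_{2n+1}$. Since $x\cdot[a_i,a_j]=[a_{i+1},a_j]+[a_i,a_{j+1}]$, the sum for $x\cdot\su$ telescopes to $-[a_0,a_{2n}]$. Thus
\[
[x,\su]+[y,\sv]=0.
\]
These solutions correspond to the derivations studied by Tsunogai \cite{Ts95}.

\begin{lem}\label{onesolution}
Let $\xi,\eta\in\Lambda$ have degree at most $l$, where $l<n$. If $\xi\cdot\su+\eta\cdot\sv=0$, then $(\xi,\eta)=(\zeta x,\zeta y)$ for some $\zeta\in\Lambda$.
\end{lem}

\begin{proof}
Recall that $\Lambda=\bigoplus_jTx^j$. After subtracting a pair $(\zeta x,\zeta y)$ of degree at most $l$, we may assume that $\xi\in T$. Write $\eta=\sum_j\eta_jx^j$ with $\eta_j\in T$. We must show that $\xi=\eta=0$.

Call the letter $a_i$ small if $i<l$, and large otherwise. Only small letters occur in $\xi$ and in the $\eta_j$. Let $\su'$ be the part of the sum $\su$ with $i\geq l$. It is non-zero and involves only large letters, while each word of $\su-\su'$ has exactly one large letter.

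Expand the relation in the free algebra $T$. Each word of $\eta\cdot\sv=\sum_j\eta_j\cdot a_{2n+j}$ has exactly one large letter. So the words which have two large letters and end in a large letter add up to the associative product $\xi\su'$. Hence $\xi\su'=0$ and $\xi=0$. Now the words which end in a large letter add up to $\sum_j\eta_ja_{2n+j}$, and so $\eta=0$.
\end{proof}

Further solutions come from linear changes of variables. For $\lambda\in\Q$, let $\theta_\lambda$ be the automorphism of $\Lambda$ with $\theta_\lambda(x)=x+\lambda y$ and $\theta_\lambda(y)=y$. Let $\Lambda(m,e)$ be the span of the words of length $m$ in which $y$ occurs at most $e$ times.

\begin{lem}\label{independent}
If $\lambda_1,\dots,\lambda_s$ are distinct and $m\geq s(e+1)$, then the sum of the subspaces $\theta_{\lambda_i}(\Lambda(m,e))$ is direct.
\end{lem}

\begin{proof}
By symmetry, it suffices to show that the first subspace meets the sum of the others trivially. Applying $\theta_{-\lambda_1}$, we may assume that $\lambda_1=0$. Take $0\neq\xi\in\Lambda(m,e)$. Among the words of $\xi$ choose one with the largest number of letters $y$, and let $I_1$ be the set of positions of these letters. Choose pairwise disjoint sets $I_2,\dots,I_s$ of $e+1$ positions each, all outside $I_1$.

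Define a linear form on $(\Q x\oplus\Q y)^{\otimes m}$ by applying $y^*$ at the positions in $I_1$, the form $x^*-\lambda_i^{-1}y^*$ at the positions in $I_i$ for $i\geq2$, and $x^*$ elsewhere. Its value on $\xi$ is the coefficient of the chosen word. For $i\geq2$ it vanishes on $\theta_{\lambda_i}(\Lambda(m,e))$, because the image of each word has the factor $x+\lambda_iy$ at some position in $I_i$.
\end{proof}

Let $V$ be a finite-dimensional $\Q$-vector space. An element of the free Lie algebra on $\Q x\oplus\Q y\oplus V$ has \textit{bidegree} $(k,l)$ if it is homogeneous of degree $k$ in $V$ and of total degree $l$ in $x,y$. Given such an element $E$ and a linear map $\beta:V\to L\otimes\Q$, we write $E(\beta)$ for the image of $E$ under the homomorphism which extends $\beta$ and fixes $x$ and $y$.

\begin{pro}\label{separation}
Let $u_1,\dots,u_b,v_1,\dots,v_b\in V$ be linearly independent, and let $\mathfrak s$ be the ideal generated by the elements $s_i=[x,u_i]+[y,v_i]$. Let $E\notin\mathfrak s$ have bidegree $(k,l)$ with $k\geq1$. Then for every sufficiently large $n$ there is a linear map $\beta:V\to L_{2n+1}\otimes\Q$ such that $s_i(\beta)=0$ for all $i$ and $E(\beta)\neq0$.
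\end{pro}

\begin{proof}
Complete the $u_i,v_i$ to a basis of $V$ by elements $w_{b+1},\dots,w_s$. Define
\[
\beta(u_i)=\theta_i(\su),\qquad\beta(v_i)=\theta_i(\sv)+i\,\theta_i(\su),\qquad\beta(w_j)=\theta_j(\sv).
\]
Then $s_i(\beta)=\theta_i([x,\su]+[y,\sv])=0$. So $\beta$ induces a homomorphism of $\Lambda$-modules from
\[
M=\bigoplus_{i\leq b}\frac{\Lambda u_i\oplus\Lambda v_i}{\Lambda(xu_i+yv_i)}\ \oplus\ \bigoplus_{j>b}\Lambda w_j
\]
to $L\otimes\Q$. Let $M_{\leq l}$ be the part of $M$ with coefficients of degree at most $l$.

We claim that this homomorphism is injective on $M_{\leq l}$ when $n$ is large. The element $\xi u_i+\eta v_i$ is sent to
\[
\theta_i\bigl(\theta_i^{-1}(\xi+i\eta)\cdot\su+\theta_i^{-1}(\eta)\cdot\sv\bigr).
\]
If this is zero, then Lemma \ref{onesolution} gives $(\xi+i\eta,\eta)\in\Lambda(x+iy,y)$, that is, $(\xi,\eta)\in\Lambda(x,y)$. The same lemma, with $\xi=0$, applies to the summands $\Lambda w_j$. So the map is injective on each summand of $M_{\leq l}$. It sends the $i$th summand into $\sum_{m\geq2n+1}\theta_i(\Lambda(m,l+2))$, and the claim follows from Lemma \ref{independent}.

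A homogeneous basis of $M_{\leq l}$ is therefore sent to linearly independent elements with degrees between $2n+1$ and $2n+1+l$. Brackets of these elements have larger degree. By the Shirshov--Witt theorem, the free Lie algebra on $M_{\leq l}$ embeds in $L\otimes\Q$.

By Lazard elimination, the quotient by $\mathfrak s$ of the ideal generated by $V$ is the free Lie algebra on $M$. The image of $E$ in it is a non-zero element of the free Lie algebra on $M_{\leq l}$. Hence $E(\beta)\neq0$.
\end{proof}

\section{Examples of flexible complexes}\label{flexible}

This section is devoted to the proof of Theorem \ref{covers}. The classes $\varphi$ and $\chi$ will be dual to two disjoint collections of graphs in a long cyclic cover. We will need each collection to detect all $2$-cycles, and we will need cohomology classes which can be prescribed on the members of the collections one at a time.

\begin{proof}[Proof of Theorem \ref{covers}]
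Let $\psi:G\to\Z$ be an epimorphism with free kernel $N$. The group $G$ is torsion-free, and it is virtually compact special by Proposition \ref{special}. Since $G$ is finitely presented, it is an HNN extension whose vertex group $B$ and edge group $A$ are finitely generated subgroups of $N$, with a stable letter $t$ such that $\psi(t)=1$ \cite{BS78}. If $A=1$, then $G$ is free, and we are done because graphs are flexible. So let $A\neq1$.

As $A$ and $B$ are free, the splitting is realized by a finite aspherical $2$-complex $X$ whose vertex space and edge space are graphs. Let $\tX$ be its infinite cyclic cover with fundamental group $N$. Choose a height function $h:\tX\to\R$ with $h(tz)=h(z)+1$, such that $Y=h^{-1}(0)$ is a copy of the edge space with $\pi_1(Y)=A$. We subdivide $X$ so that $Y$ is a subcomplex with a product neighbourhood.

Let $P$ be a finitely generated free factor of $N$ containing $A$, and let $R$ be a finite graph with fundamental group $P$. There are maps $Y\to R\to\tX$ which realize $A\leq P\leq N$, and their composite is homotopic to the inclusion.

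Since $P$ is quasiconvex, only finitely many double cosets $PgP$ satisfy $P\cap gPg^{-1}\neq1$ \cite{GMRS98}. So we can fix $d\geq1$ such that
\begin{itemize}
\item $P\cap gPg^{-1}=1$ whenever $|\psi(g)|\geq d$, and
\item the image of $R$ lies in $h^{-1}(-d,d)$.
\end{itemize}
Put $G_1=\psi^{-1}(2d\Z)$, $P_1=P$ and $P_2=t^dPt^{-d}$. The free factors $P_1$ and $P_2$ are each malnormal in $N$. By the choice of $d$, it follows that $\{P_1,P_2\}$ is a malnormal family in $G_1$. Let $P_1'$, $P_2'$ and $K\unlhd G_1$ be given by Proposition \ref{filling}.

We call a normal subgroup $U$ of finite index in $G_1$ \textit{admissible} if $K\leq U$ and $U\cap P_i=P_i'$ for $i=1,2$. Admissible subgroups exist, because $G_1/K$ is residually finite. A normal subgroup of finite index which lies between $K$ and an admissible subgroup is again admissible. For a prime $q$, consider the following property of an admissible subgroup $U$.
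\begin{enumerate}
\item[$(\mathrm E_q)$] Every homomorphism from a $G_1$-conjugate of $P_1'$ to $\F_q$ extends to a homomorphism $U\to\F_q$ which vanishes on all $G_1$-conjugates of $P_2'$.
\end{enumerate}
It passes to smaller admissible subgroups.

\begin{claim}\label{modq}
Every admissible subgroup $U$ contains an admissible subgroup with property $(\mathrm E_q)$.
\end{claim}

\begin{proof}
By Proposition \ref{good}, there is an admissible $U'\leq U$ such that the restriction $H^2(U/K;\F_q)\to H^2(U'/K;\F_q)$ is zero. Let $f:gP_1'g^{-1}\to\F_q$ be a homomorphism.

By Proposition \ref{filling}(3), $H_1(K)$ is the direct sum of the abelianizations of the free factors. The group $G_1$ permutes these summands as it permutes the cosets of $P_1K$ and $P_2K$. The stabilizer in $U$ of the summand $H_1(gP_1'g^{-1})$ is
\[
U\cap gP_1Kg^{-1}=g(U\cap P_1)Kg^{-1}=K,
\]
and this group acts trivially. So $f$ extends to a $U$-invariant homomorphism $\tilde f:K\to\F_q$ which vanishes on the summands outside this $U$-orbit. In particular, $\tilde f$ vanishes on all conjugates of $P_2'$.

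The transgression of $\tilde f$ lies in $H^2(U/K;\F_q)$ and restricts to zero on $U'/K$. By the five-term exact sequence, $\tilde f$ extends to $U'$.
\end{proof}

Let $U$ be admissible, and let $X_U$ be the corresponding cover of $\tX/\langle t^{2d}\rangle$. Let $Z=Z_U$ be its pullback to $\tX$. This is a finite cover of $\tX$, possibly disconnected, and we pull $h$ back to it. The translation $t^{2d}$ lifts to a translation $\tau$ of $Z$ with $Z/\langle\tau\rangle=X_U$. The components of $Z$ are aspherical and have free fundamental groups. Hence
\begin{equation}\label{noH2}
H_2(Z;\F_q)=0\quad\text{for every prime }q.
\end{equation}

Let $R_1,\dots,R_e$ be the components of the pullback of $Z\to\tX$ to $R$. Each of them is the cover of $R$ with group $P_1'$, and $\pi_1(R_c)$ maps isomorphically onto a $G_1$-conjugate of $P_1'$ in $U$. Lifting the homotopy above, we get a decomposition
\[
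h^{-1}(0)=Y_1\sqcup\dots\sqcup Y_e\subseteq Z
\]
into unions of components, together with maps $Y_c\to R_c\to Z$ whose composites are homotopic to the inclusions.

\begin{claim}\label{bounded}
There is an integer $r\geq1$, depending on $U$, such that $\dim H^2_c(Z;\F_q)\leq r$ for all primes $q$. For each $q$, only finitely many elements of $H^2_c(Z)$ are killed by $q$.
\end{claim}

\begin{proof}
The cellular chain complex of $Z$ consists of finitely generated free $\Z[\tau^{\pm1}]$-modules, and $H=H^2_c(Z)$ is the cokernel of the dual of $\partial_2$. By \eqref{noH2}, the map $\partial_2$ is injective modulo $q$. So one of its minors of size $\operatorname{rank}C_2$ is non-zero modulo $q$. The dimension of $H/qH=H^2_c(Z;\F_q)$ is at most the difference between the highest and the lowest degree of that minor. There are finitely many minors, which gives $r$.

Since $H/qH$ is finite, Nakayama's lemma shows that the localization of $H$ at the prime ideal $(q)$ of $\Z[\tau^{\pm1}]$ is zero. So the elements killed by $q$ form a finitely generated torsion $\F_q[\tau^{\pm1}]$-module, which is finite.
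\end{proof}

\begin{claim}\label{integral}
There is an admissible $U$ such that $H^1_c(Z)\to H^1(R_c)$ is onto for $c=1,\dots,e$.
\end{claim}

\begin{proof}
We first show that the cokernels of these maps are $q$-divisible when $U$ has property $(\mathrm E_q)$. Let $f\in H^1(R_c;\F_q)$. It extends to a class on $X_U$ which vanishes on the conjugates of $P_2'$. The pullback of this class to $Z$ vanishes on $h^{-1}(\pm d)$, because $t^dAt^{-d}\leq P_2$. So its restriction to $h^{-1}[-d,d]$ comes from a class relative to $h^{-1}(\pm d)$. Extending by zero, we obtain $\beta\in H^1_c(Z;\F_q)$ which restricts to $f$ on $R_c$.

By Claim \ref{bounded}, the integral Bockstein of $\beta$ is fixed by $\tau^n$ for arbitrarily large $n$. For such $n$, the class $\beta-\tau^n\beta$ lifts to $H^1_c(Z)$. If $n$ is large, it still restricts to $f$ on $R_c$. This proves the $q$-divisibility.

Now take $U_0$ with property $(\mathrm E_2)$. Its cokernels are finitely generated and $2$-divisible, hence finite. By Claim \ref{modq}, there is an admissible $U\leq U_0$ which has $(\mathrm E_q)$ for all primes $q$ dividing their orders. Each graph $R_c$ of $U$ maps isomorphically onto one of the graphs of $U_0$, and compactly supported classes pull back along the finite cover $Z_U\to Z_{U_0}$. So each cokernel for $U$ is a quotient of a cokernel for $U_0$. Being divisible by all the primes in its order, it is zero.
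\end{proof}

Fix $U$ as in Claim \ref{integral} and $r$ as in Claim \ref{bounded}. Put $Z_m=Z/\langle\tau^m\rangle$. Since $H^2(Z_m;\F_q)$ is a quotient of $H^2_c(Z;\F_q)$, we have
\begin{equation}\label{dimbound}
\dim H_2(Z_m;\F_q)\leq r\quad\text{for all }m\text{ and }q.
\end{equation}
Let $S\subseteq Z_m$ be a union of components of level sets of integer height, and let $z\in H_2(Z_m;\F_q)$. Near $S$, the cycle $z$ is the product of an interval with a $1$-cycle $z\cap S$ of $S$. The class $\alpha_S\in H^1(Z_m)$ dual to $S$ satisfies
\begin{equation}\label{slice}
\langle\alpha_S\cup\beta,z\rangle=\pm\langle\beta,z\cap S\rangle\quad\text{for all }\beta\in H^1(Z_m).
\end{equation}
Let $\lambda_c(z)$ be the image of $z\cap Y_c$ in $H_1(R_c;\F_q)$.

\begin{claim}\label{detect}
If $\lambda_c(z)=0$ for all $c$, then $z=0$.
\end{claim}

\begin{proof}
Lift $z$ to a locally finite $\tau^m$-invariant cycle $\tilde z$ of $Z$. By hypothesis, its slice at height $0$ is the boundary of a finite $2$-chain $w$ of $Z$. The part of $\tilde z$ between the heights $0$ and $2dmk$ can therefore be capped off, using $w$ and $\tau^{mk}w$, to a finite $2$-cycle. This cycle is zero by \eqref{noH2}. For large $k$, a whole period of this part lies outside the supports of the two caps. Hence $z=0$.
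\end{proof}

For each $c$, choose finitely many classes in $H^1_c(Z)$ whose restrictions generate $H^1(R_c)$. Choose $s\geq1$ such that all these classes are supported in $h^{-1}(-2ds,2ds)$, and put $\sigma=\tau^s$. Let $m>s(2er+1)$ be a prime which does not divide $[G_1:U]$. Then $Z_m$ is a connected finite cover of $X$.

Divide $\{0,1,\dots,2er-1\}$ into $2e$ blocks $J_{i,c}$ of $r$ consecutive integers, where $i\in\{1,2\}$ and $1\leq c\leq e$. Let $S_i$ be the image in $Z_m$ of
\[
\bigcup_{c=1}^e\ \bigcup_{n\in J_{i,c}}\sigma^nY_c,
\]
and put $\varphi=\alpha_{S_1}$ and $\chi=\alpha_{S_2}$.

\begin{claim}
With these two classes, the complex $Z_m$ is flexible.
\end{claim}

\begin{proof}
Since $S_1$ and $S_2$ are disjoint, $\varphi\cup\chi=0$. Suppose that $\Theta$ is not onto. As $Z_m$ has dimension two, $\operatorname{Hom}(H^2(Z_m),\F_q)=H_2(Z_m;\F_q)$. So there are a prime $q$ and $z_1,z_2\in H_2(Z_m;\F_q)$, not both zero, such that
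\[
\langle\varphi\cup\beta,z_1\rangle+\langle\chi\cup\beta,z_2\rangle=0\quad\text{for all }\beta\in H^1(Z_m).
\]

Fix $i$, $c$ and $n\in J_{i,c}$, and let $\gamma$ be one of the classes chosen for $R_c$. The class $\sigma^n\gamma$ is supported between the heights $2ds(n-1)$ and $2ds(n+1)$. This open set embeds in $Z_m$, where it meets $S_1\cup S_2$ exactly in $\sigma^nY_c$. Take for $\beta$ the extension of $\sigma^n\gamma$ by zero. Then \eqref{slice} gives $\langle\gamma|_{R_c},\lambda_c(\sigma^{-n}z_i)\rangle=0$. As $\gamma$ varies, we obtain
\[
\lambda_c(\sigma^{-n}z_i)=0\quad\text{for all }n\in J_{i,c}.
\]
By \eqref{dimbound} and the Cayley--Hamilton theorem, the span of these $r$ consecutive translates of $z_i$ is invariant under $\sigma^{\pm1}$. So it contains $z_i$, and $\lambda_c(z_i)=0$. This holds for all $c$ and $i$, which contradicts Claim \ref{detect}.
\end{proof}

The last claim completes the proof of the theorem.
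\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{The embedding criterion}

\begin{proof}[Proof of Theorem \ref{criterion}]
Put $\Gamma=\pi_1(X)$, and let $\varphi,\chi$ be as in \eqref{theta}. A homomorphism from $\Gamma$ to $F/F_k$ ($k\geq2$) or to $\hF$ will be called \textit{normalized} if it sends each $g$ to $x^{\varphi(g)}y^{\chi(g)}$ in $F/F_2$. Let $\mathcal H$ be the space of normalized homomorphisms $\Gamma\to\hF$. It is a closed subspace of a finite power of $\hF$, so it is completely metrizable. We will show that it is non-empty and that its generic element is injective.

For $k\geq2$ consider the map
\begin{align*}
\mu_k:H^1(X)\otimes L_k&\longrightarrow H^2(X)\otimes L_{k+1},\\
\beta\otimes a&\longmapsto(\varphi\cup\beta)\otimes[x,a]+(\chi\cup\beta)\otimes[y,a].
\end{align*}
It is onto, by flexibility and \eqref{generation}. We identify its source with $\operatorname{Hom}(\Gamma,L_k)$ and its target with $H^2(X;L_{k+1})$.

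A normalized homomorphism $\rho:\Gamma\to F/F_{k+1}$ lifts to $F/F_{k+2}$ if and only if the usual obstruction $o(\rho)\in H^2(X;L_{k+1})$ vanishes. Since $L_k$ is central in $F/F_{k+1}$, the pointwise product $\beta\rho$ is again a normalized homomorphism for each $\beta\in\operatorname{Hom}(\Gamma,L_k)$.

\begin{claim}\label{obstruction}
We have $o(\beta\rho)=o(\rho)\pm\mu_k(\beta)$, with a sign which depends only on conventions.
\end{claim}

\begin{proof}
We may assume that $X$ is the complex of a presentation with generators $c_j$. Choose lifts $f_j\in F$ of the elements $\rho(c_j)$. Then $o(\rho)$ is represented by the cochain which assigns to a relator $w$ the class of $w(f_1,f_2,\dots)$ in $L_{k+1}$.

As $k\geq2$, the group $D=F_k/F_{k+2}$ is abelian, and $F_2$ acts trivially on it. So $D$ is a $\Gamma$-module, and there is an exact sequence
\[
0\longrightarrow L_{k+1}\longrightarrow D\longrightarrow L_k\longrightarrow0.
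\]
For $b\in D$ with image $\bar b\in L_k$, we have $gb-b=[\varphi(g)x+\chi(g)y,\bar b]$. The connecting homomorphism of this sequence is the cup product with its extension class, so it equals $\pm\mu_k$.

Let $b_j\in F_k$ lift $\beta(c_j)$. Replacing $f_j$ by $b_jf_j$ changes the value of $w$ in $D$ by $\sum_j(\partial w/\partial c_j)\,b_j$. This is the coboundary of the $D$-valued cochain $(b_j)$, and so it represents the image of $\beta$ under the connecting homomorphism.
\end{proof}

\begin{claim}\label{lifting}
The space $\mathcal H$ is non-empty. If $\rho\in\mathcal H$, $k\geq2$ and $\beta\in\ker\mu_k$, then there is $\rho'\in\mathcal H$ with $\rho'\equiv\beta\rho$ modulo $\hF_{k+1}$.
\end{claim}

\begin{proof}
Let $j\geq2$ and let $\bar\rho:\Gamma\to F/F_{j+1}$ be normalized. By Claim \ref{obstruction} and the surjectivity of $\mu_j$, we can multiply $\bar\rho$ by an element of $\operatorname{Hom}(\Gamma,L_j)$ so that it lifts to $F/F_{j+2}$. Repeating this with $j+1,j+2,\dots$, we obtain in the limit an element of $\mathcal H$ which agrees with $\bar\rho$ modulo $\hF_j$.

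The obstruction to a normalized homomorphism from $\Gamma$ to the Heisenberg group $F/F_3$ is $\pm\varphi\cup\chi=0$. So the first assertion follows with $j=2$. For the second, Claim \ref{obstruction} shows that $\beta\rho:\Gamma\to F/F_{k+1}$ lifts to $F/F_{k+2}$, and we take $j=k+1$.
\end{proof}

\begin{claim}\label{dense}
For $1\neq g\in\Gamma$, the open set $\{\rho\in\mathcal H:\rho(g)\neq1\}$ is dense in $\mathcal H$.
\end{claim}

\begin{proof}
Let $\rho\in\mathcal H$ satisfy $\rho(g)=1$. We use the notation of Subsection \ref{liefacts}. Put $V=H_1(X;\Q)$, and let $z_j\in V$ be the class of $g_j$. Let $\mathfrak f$ be the completion of the free Lie algebra on $\Q x\oplus\Q y\oplus V$. We order bidegrees lexicographically, with the degree in $V$ first. The \textit{leading term} of a non-zero element of $\mathfrak f$ is its non-zero component of least bidegree. For a Lie series $C(t_1,\dots,t_n)$ put
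\[
C^\rho=C\bigl(\log\rho(g_1)+z_1,\ \dots,\ \log\rho(g_n)+z_n\bigr)\in\mathfrak f.
\]

Let $w_1,\dots,w_b$ be a basis of $H_2(X;\Q)$, and write $R_i$ for the relation $R_{w_i}$ from (c). Define
\[
u_i=\sum_j\langle\varphi\cup e_j,w_i\rangle z_j,\qquad v_i=\sum_j\langle\chi\cup e_j,w_i\rangle z_j.
\]
These $2b$ vectors are the images of a basis under the transpose of $\Theta\otimes\Q$, so they are linearly independent. Since $\rho$ is a homomorphism, $R_i^\rho$ has no terms of degree $0$ in $V$. It has no term of bidegree $(1,0)$ either. As $\log\rho(g_j)$ begins with $\varphi(g_j)x+\chi(g_j)y$, the leading term of $R_i^\rho$ is
\[
s_i=[x,u_i]+[y,v_i].
\]
Let $\mathfrak s$ be as in Proposition \ref{separation}, and let $\mathfrak j$ be the closed ideal of $\mathfrak f$ generated by the $R_i^\rho$.

Write $\log g=C(\log g_1,\dots,\log g_n)$ in $\mathfrak g$. The continuous homomorphism $\mathfrak f\to\mathfrak g$ with $x,y\mapsto0$ and $z_j\mapsto\log g_j$ kills $\mathfrak j$. It sends $C^\rho$ to $\log g$, which is non-zero because $\Gamma$ is residually torsion-free nilpotent. Hence $C^\rho\notin\mathfrak j$.

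Next we show that some element of the closed set $C^\rho+\mathfrak j$ has its leading term outside $\mathfrak s$. A non-zero element of $\mathfrak s$ of bidegree $(k,l)$ is a sum of iterated brackets of generators with the $s_i$. Replacing $s_i$ by $R_i^\rho$, we see that it is the leading term of an element of $\mathfrak j$ whose terms all have total degree at least $k+l$. Suppose that all leading terms of elements of $C^\rho+\mathfrak j$ lie in $\mathfrak s$, and take an element of this coset whose terms have degree at least $k$ in $V$. Subtracting a convergent series of elements of $\mathfrak j$, we can remove its components of bidegrees $(k,0),(k,1),\dots$ one after another. By induction on $k$, the coset contains elements arbitrarily close to $0$. This contradicts $C^\rho\notin\mathfrak j$.

So let $C'\in C^\rho+\mathfrak j$ have leading term $E\notin\mathfrak s$, of bidegree $(k,l)$. We have $k\geq1$, because $\rho(g)=1$. Let $m>l$ be a large odd integer. Proposition \ref{separation} gives $\beta:V\to L_m\otimes\Q$ with $s_i(\beta)=0$ for all $i$ and $E(\beta)\neq0$. The value of $(\mu_m\otimes\Q)(\beta)$ on $w_i$ is $s_i(\beta)$. So, after multiplying $\beta$ by a positive integer, we may assume that $\beta\in\operatorname{Hom}(\Gamma,L_m)$ and $\mu_m(\beta)=0$. We still have $E(\beta)\neq0$, since $E$ is homogeneous in $V$.

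By Claim \ref{lifting}, there is $\rho'\in\mathcal H$ with $\rho'\equiv\beta\rho$ modulo $\hF_{m+1}$. Consider the continuous homomorphism $\mathfrak f\to\prod_jL_j\otimes\Q$ which fixes $x$ and $y$ and is given on $V$ by
\[
z_j\longmapsto\log\rho'(g_j)-\log\rho(g_j)=\beta(z_j)+(\text{terms of degree greater than }m).
\]
It kills $\mathfrak j$, because $\rho'$ is a homomorphism, and it sends $C^\rho$, and therefore $C'$, to $\log\rho'(g)$. A component of bidegree $(k',l')$ is sent to a series which starts in degree at least $k'm+l'$. Since $m>l$, this exceeds $km+l$ whenever $(k',l')>(k,l)$. So the component of $\log\rho'(g)$ of degree $km+l$ is $E(\beta)\neq0$.

Thus $\rho'(g)\neq1$, while $\rho'\equiv\rho$ modulo $\hF_m$. As $m$ is arbitrarily large, the claim follows.
\end{proof}

The group $\Gamma$ is countable. By Claims \ref{lifting} and \ref{dense} and Baire's theorem, $\mathcal H$ contains an injective homomorphism.
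\end{proof}

\subsection{Subgroups of parafree groups}

\begin{proof}[Proof of Theorem \ref{main}]
The three properties in (3) pass to subgroups and overgroups of finite index. So Proposition \ref{necessary} gives (1)$\Rightarrow$(3). Lemma \ref{hull} gives (2)$\Rightarrow$(1).

Assume (3). If $G$ is virtually free, then (2) is clear. Otherwise, after passing to a subgroup of finite index, we may assume that $G$ maps onto $\Z$ with free kernel. By Proposition \ref{special}, we may also assume that $G$ is residually torsion-free nilpotent. By Theorem \ref{covers}, a subgroup of finite index in $G$ is the fundamental group of a flexible complex. This subgroup embeds in $\hF$ by Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
There are only countably many hyperbolic groups up to isomorphism. For each one that satisfies (3), choose a copy in $\hF$ of a subgroup of finite index. Now apply Lemma \ref{hull} to the union of these copies.
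\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
By Corollary \ref{universal}, it is enough to verify condition (3). One-relator groups with torsion or with negative immersions are virtually free-by-cyclic by \cite{KL24}, and they are hyperbolic and locally quasiconvex by \cite{Li25a}.

A convex cocompact Kleinian group of infinite covolume is hyperbolic, and it is locally quasiconvex by a theorem of Thurston \cite[Proposition 7.1]{Mo84}. It is virtually compact special \cite{Wi21}, its rational cohomological dimension is at most two, and its second $L^2$-Betti number vanishes \cite{LL95}. Hyperbolic groups with these three properties are virtually free-by-cyclic \cite{KL24}.
\end{proof}

\begin{rem*}
The passage to finite index cannot be avoided, even for torsion-free groups. The fundamental group of the closed non-orientable surface $S$ of genus three satisfies (3). If it embedded in a free pro-$2$ group, its closure would be free of rank at least two. The non-degenerate cup product form on $H^1(S;\F_2)\cong\F_2^3$ would then vanish on a plane, which is impossible. By Proposition \ref{necessary}, this group lies in no parafree group.

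The parafree groups produced above are only known to be countable. We do not know which of the groups in Theorem \ref{main} virtually embed in a finitely generated parafree group.
\end{rem*}

\end{document}
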